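\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newtheorem{thm}{Theorem}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}

\newcommand{\norm}[1]{\Vert#1\Vert}
\newcommand{\jb}[1]{\langle#1\rangle}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}
\def\eps{\varepsilon}
\def\e{\mathrm e}
\def\im{\mathrm i}
\def\di{\mathrm d}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\E{\mathbb E}
\def\cG{\mathcal G}
\def\hG{\widehat{\mathcal G}}
\def\cQ{\mathcal Q}
\def\cD{\mathcal D}
\def\cE{\mathcal E}
\def\cN{\mathcal N}
\def\cA{\mathcal A}
\def\cM{\mathcal M}

\begin{document}

\title[The mean free path at weak disorder]{Exponential decay of the averaged
Green function on the scale of the mean free path}
\author{Claude}
\date{Autonomous unpublished manuscript}

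\begin{abstract}
Exponential decay at all distances, at the rate of order $\lambda^2$ given by
Fermi's golden rule, is proved for the averaged Green function of
$H=-\Delta+\lambda V$ on $\R^d$, $d\ge2$, at real positive energies and fixed
small $\lambda$. Here $V$ is a Gaussian field with analytic spectral density,
and no infrared cutoff is imposed. The self energy continues across the real
axis and converges there to its Born approximation, uniformly over all momenta.
\end{abstract}
\maketitle

\section{Introduction}

A wave in a weakly disordered medium is described by the operator
\begin{equation*}
 H \ = \ -\Delta+\lambda V \qquad\text{on } L^2(\R^d),\quad d\ge2 ,
\end{equation*}
with $\lambda>0$ small. Writing $\jb q=(1+|q|^2)^{1/2}$, we assume:
\begin{enumerate}
\item $V$ is a centered stationary Gaussian field with spectral density $u^2$,
\[
 \E\, V(x)V(0)=\int \e^{\im q\cdot x}u(q)^2\frac{\di q}{(2\pi)^d},
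\]
where $u$ is real and even and $u(0)\ne0$.
\item For some $\delta>0$, $u$ extends holomorphically to
$\{|\Im q|<\delta\jb{\Re q}\}$, and $|u(q)|^2\le C\jb q^{-d-\delta}$ there.
\end{enumerate}
The covariances $\e^{-|x|^2}$ and $\e^{-|x|}$, all Mat\'ern covariances, and
their anisotropic versions are included. Almost surely $V$ is continuous and
$O(\jb x)$, so $H$ is essentially self-adjoint on $C_c^\infty$.

For $\Im z>0$ the {\em averaged resolvent} $\E(H-z)^{-1}$ commutes with
translations. Its symbol is a matrix element of the resolvent of a fibre
operator on the probability space \cite{Sch,DS}, continuous in the momentum $k$
and holomorphic in $z$. It defines the {\em self energy} $\Gamma_\lambda$ by
\begin{equation*}
 \hG(k;z) \ = \ \bigl(k^2-z-\lambda^2\Gamma_\lambda(z;k)\bigr)^{-1}.
\end{equation*}
The convolution kernel $\cG(x;z)$ is the {\em averaged Green function}. By the
second order resolvent expansion, $\hG-(k^2-z)^{-1}=O(\jb k^{-4})$. So for
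$d\le3$, $\cG$ differs from the free Green function $G_0(x;z)$ by a continuous
function.

The transport theory of disordered media \cite{Foldy,Edwards} begins by
replacing $\Gamma_\lambda$, on the real axis, with the Born term
\begin{equation*}
 \Gamma_0(z;k) \ = \ \int\frac{u(p-k)^2}{p^2-z}\frac{\di p}{(2\pi)^d}.
\end{equation*}
For $E>0$ and a unit vector $e$, put $\Gamma_*(E,e)=\Gamma_0(E+\im0;\sqrt E e)$.
Its imaginary part is the golden rule scattering rate, and it determines the
{\em mean free path} $\ell$:
\begin{equation*}
 \gamma(E,e)=\pi\!\int u(p-\sqrt Ee)^2\,\delta(p^2-E)\frac{\di p}{(2\pi)^d}>0,
 \qquad \ell(E,e)=\frac{\sqrt E}{\lambda^2\gamma(E,e)} .
\end{equation*}
The prediction is that $\cG(x;E+\im0)$ is an outgoing wave damped by the factor
$\e^{-|x|/2\ell}$. Our main result establishes this damping at fixed disorder
and at all distances.

For the lattice model, Schenker \cite{Sch} showed that the self energy tends to
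the Born term at each fixed non-real $z$. He pointed out that nothing follows
on the real axis, and conjectured that the density of states stays bounded at
regular energies as $\lambda\to0$. He proved H\"older equicontinuity of the
integrated density of states with exponents up to $1/2$; see also \cite{HKS}.
Fischer and Hasler \cite{FH} have raised the exponent to any number below $2/3$.

Magnen, Poirot and Rivasseau \cite{MPR} began a program to construct the
averaged Green function of the continuum Gaussian model inside the spectrum, by
showing that the disorder generates a mass of order $\lambda^2$. Within that
program Poirot \cite{Poirot} obtained power law decay in $d=2$, after decoupling
from the potential all momenta with $|p^2-E|\lesssim\lambda^2\log^2\lambda$. The
work on kinetic limits and quantum diffusion \cite{EY,ESY,BDH} reaches times
$\lambda^{-2-c}$, or $\Im z\ge\lambda^{2+c}$. On the real axis, exponential
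decay of the average is known for Cauchy disorder and its perturbations
\cite{Lloyd,SW} and for certain band matrices \cite{DPS}. The recent preprints
\cite{OA1,OA2} address the spectral type of the lattice model, which is a
different question and is not used here. We know of no earlier proof of decay
at the golden rule rate for a Schr\"odinger operator in $d\ge2$.

\begin{thm}\label{thm}
Let $d=2$ or $3$, let $I\subset(0,\infty)$ be compact and let $0<\eps<1$. There
is $\lambda_0>0$ such that for $0<\lambda\le\lambda_0$, $E\in I$ and every
$x\neq0$, the limit $\cG(x;E+\im0)$ exists and, with $e=x/|x|$,
\begin{multline}\label{eq:main}
 \bigl|\cG(x;E+\im0)-G_0\bigl(x;E+\lambda^2\Gamma_*(E,e)\bigr)\bigr|\\
 \le \ \lambda^{1/3}\,\jb x^{-\frac{d-1}2}
 \exp\Bigl(-(1-\eps)\frac{|x|}{2\ell(E,e)}\Bigr).
\end{multline}
\end{thm}

For $|x|\ge1$ the modulus of the free term in \eqref{eq:main} is comparable to
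$|x|^{-(d-1)/2}\exp(-(1+O(\lambda^2))|x|/2\ell)$. This gives the first two parts
of the following corollary. The third is the analogue for our model of
Schenker's conjecture.

\begin{cor}\label{cor}
Under the hypotheses of Theorem \ref{thm}:
\begin{enumerate}
\item[(i)] $|\cG(x;E+\im0)|\le C|x|^{-(d-1)/2}\e^{-(1-\eps)|x|/2\ell}$ for all
$|x|\ge1$, with $C$ independent of $\lambda$.
\item[(ii)] For each $M$, the ratio of the two Green functions in
\eqref{eq:main} tends to $1$ as $\lambda\to0$, uniformly for
$1\le|x|\le M\ell\log(1/\lambda)$. In particular (i) is false with $1+\eps$ in
place of $1-\eps$.
\item[(iii)] The integrated density of states satisfies
$|N_\lambda'(E)-N_0'(E)|\le C\lambda^{1/3}$ on $I$.
\end{enumerate}
\end{cor}

Information near the energy shell $k^2=E$ would not suffice for such a result,
since exponential decay requires analyticity of the symbol at every real $k$.
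Formally, the fourth order term of the self energy contains three free Green
functions in parallel and is singular at $|k|=3\sqrt E$. Higher terms are
singular at $5\sqrt E,7\sqrt E,\dots$ All these singularities have to be moved
off the real axis by the damping that one is trying to establish.

The proof rests on complex scaling \cite{AC} in the directions {\em
perpendicular} to $x$. Take $e=e_1$ and stretch $x_\perp$ by a factor $\zeta$.
The axis stays fixed. So, up to a Jacobian, $\cG(re_1;E+\im0)$ is also the
averaged Green function of $L_0+\lambda V_\zeta$, where
\begin{equation}\label{eq:L0}
 L_0=L_0(p)=p_1^2+\zeta^{-2}p_\perp^2-E,\qquad V_\zeta(x)=V(x_1,\zeta x_\perp),
\end{equation}
and $p=-\im\nabla$. For $\zeta=\e^{\im\theta}$ the operator $L_0$ damps a wave
at the rate $p_\perp^2\sin2\theta$. On the energy shell, only the two waves
running along the axis escape this damping.

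Here is the argument in outline, pretending that $V_\zeta$ is real. An axial
wave $\psi=\e^{\im\sqrt Ex_1}$ is accompanied by a scattered wave
$-\lambda L_0^{-1}V_\zeta\psi$, whose dissipation per unit volume is about
\begin{equation*}
 \lambda^2\int u(p-\sqrt Ee_1)^2\,\Im\frac1{L_0(p)}\,\frac{\di p}{(2\pi)^d}
 \ \longrightarrow \ \lambda^2\gamma \qquad(\theta\to0).
\end{equation*}
Thus the golden rule becomes a lower bound for the scaled operator with a {\em
single} typical potential, in the manner of hypocoercivity \cite{Villani}. The
Combes--Thomas argument \cite{CT} turns such a bound into exponential decay.

Two things spoil this picture: $V_\zeta$ is complex, and there are rare regions
where it is large or fails to scatter. We place absorbers in those regions by
translating some of the Gaussian variables into the complex plane, and we show
that the resulting weights are outweighed by the rarity of the regions. Complex
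translation and an expansion in large field regions were used for this problem
by Poirot \cite{Poirot}. Real dilations of the Gaussian field appear in the
Mourre estimates of Duerinckx and Shirley \cite{DS}.

The same proof controls the self energy in every dimension.

\begin{thm}\label{thm:self}
Let $d\ge2$, let $I\subset(0,\infty)$ be compact and let $0<\eps<1$. There is
$\lambda_0>0$ such that for $0<\lambda\le\lambda_0$, $E\in I$ and every unit
vector $e$, the function $(z,t)\mapsto\Gamma_\lambda(z;te)$ continues
holomorphically from $\Im z>0$, $t\in\R$, to the region
\begin{equation*}
 |z-E|+2\sqrt E\,|\Im t| \ < \ (1-\eps)\lambda^2\gamma(E,e),
\end{equation*}
and throughout this region
\begin{equation}\label{eq:self}
 \bigl|\Gamma_\lambda(z;te)-\Gamma_0(E+\im0;e\Re t)\bigr| \ \le \ \lambda^{1/3}.
\end{equation}
Moreover $|(\e^{\Delta}\cG)(re;E+\im0)|\le C\e^{-(1-\eps)r/2\ell(E,e)}$ for all
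$r\ge0$, with $C$ independent of $\lambda$.
\end{thm}

The heat kernel $\e^\Delta$ serves only to remove the short distance
singularity. Our results have three limitations. They need the analyticity of
$u$. Beyond the distances in Corollary \ref{cor}(ii) they bound $|\cG|$ from
above only. And the lattice has no dilations, so the following is not proved
here.

\begin{conj}
For the Anderson model on $\Z^d$, $d\ge2$, with independent Gaussian site
potentials, the averaged Green function decays at a rate at least $c\lambda^2$,
uniformly for $E$ in a compact set of non-critical energies inside the band.
\end{conj}

\section{Transverse scaling, absorbers, and a resolvent bound}\label{sec:tools}

Fix $I$, $0<\eps<1/3$, $E\in I$ and $e$. Our assumptions are invariant under
rotations, so we take $e=e_1$. Put $\kappa=\sqrt E$ and $\gamma=\gamma(E,e_1)$.
Constants $c,C$ depend only on $d,u,I,\eps$. The symbols $o(\cdot)$ and
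$O(\lambda^\infty)$ refer to $\lambda\to0$ with the same uniformity, and
$\lambda$ is always small. We use the parameters
\begin{equation*}
 T=\lambda^{-1/(1000d)},\qquad \theta=T^{-8},\qquad \sigma=T^{-6},
\end{equation*}
and the powers of two $r_1\in[T^9,2T^9)$ and $r_2\in[\lambda^{-1},2\lambda^{-1})$.
Let $\cQ_r$ be the tiling of $\R^d$ by dyadic cubes of side $r$, and let $\cQ$
be the union of the $\cQ_r$ over $r=1,2,4,\dots,r_2$. The center of $Q$ is
$x_Q$. The indicator of the unit cube with corner $j\in\Z^d$ is $1_j$.

For real $\zeta$ the field $V_\zeta$ has spectral density $u_\zeta^2$, where
\[
 u_\zeta(q)=\zeta^{(1-d)/2}u(q_1,q_\perp/\zeta).
\]
This function is holomorphic on a fixed disc $|\zeta-1|<3\delta_1$, with
$|u_\zeta(q)|^2\le C\jb q^{-d-\delta}$. We may take $\delta_1$ and $q_0<\pi$ so
small that $|u_\zeta(q)|\ge c$ for $|q|\le q_0$.

\subsection{The absorbers}
We first split off a small real part of the field, whose variables will be
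translated. Let $h=\jb{\cdot}^{-d-1}*\varphi^2$, where $\varphi\ne0$ is a real
even Schwartz function with Fourier transform supported in $|q|\le q_0/2$. Then
$\widehat h$ is supported in $|q|\le q_0$, $h$ is comparable to $\jb x^{-d-1}$,
and its first and second derivatives are $O(h)$. For $Q\in\cQ_r$ put
$h_Q(x)=r^{-d/2}h((x-x_Q)/r)$, so that $\sum_{Q\in\cQ}h_Q\le C$. With
independent standard Gaussians $t_Q$, let
\[
 U=\sigma\sum_{Q\in\cQ}t_Qh_Q .
\]
By Poisson summation $U$ is stationary. Its spectral density
$a(q)=\sigma^2\sum_r\widehat h(rq)^2$ is $o(1)$ and is supported in
$|q|\le q_0$.

Let $\xi$ be a real white noise independent of the $t_Q$, and set
\[
 v_\zeta=w_\zeta(p)\,\xi,\qquad w_\zeta=u_\zeta\sqrt{1-a/u_\zeta^2},
\]
with $w_\zeta=u_\zeta$ off the support of $a$. Expanding in powers of $\zeta-1$
gives a version of $v_\zeta(x)$ that is continuous in $x$ and holomorphic in
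$\zeta$, with $\overline{v_\zeta}=v_{\bar\zeta}$. For real $\zeta$, the sum
$v_\zeta+U$ has the law of $V_\zeta$.

Next we define an operator that measures the dissipation of scattered waves. In
this paragraph and the next, $\zeta=\e^{\im\theta}$. Take an even
$\chi\in C_c^\infty(\{p_\perp\ne0\})$ with $0\le\chi\le1$ such that, for all
$E\in I$,
\[
 \gamma_\chi:=\pi\int\chi(p)^2u(p-\kappa e_1)^2\delta(p^2-E)\frac{\di p}{(2\pi)^d}
 \ \ge \ \Bigl(1-\frac\eps{100}\Bigr)\gamma .
\]
The symbol $J_0(p)=\chi(p)\sqrt{\sin2\theta}\,|p_\perp|/L_0(p)$ has $n$th
derivatives $O(\theta^{-n-1/2})$. Since $\theta r_1\ge T$, a smooth truncation
of its kernel to $|x|\le r_1$ changes the symbol by
$O(\lambda^\infty)\jb p^{-2}$. Call the truncated convolution operator $J$. It
has range $r_1$ and
\begin{equation}\label{eq:J}
 \norm J\le C\theta^{-1/2},\qquad
 \norm{JL_0\psi}\le\sqrt{\sin2\theta}\,\norm{\nabla_\perp\psi}+\lambda^2\norm\psi .
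\end{equation}

For $Q\in\cQ_{r_1}$ and $\mathbf c\in\C^2$, define an axial wave and a seminorm by
\[
 \psi_{Q,\mathbf c}(x)=\sum_\pm c_\pm\e^{\pm\im\kappa(x-x_Q)_1},\qquad
 N_Q(\mathbf c)=|Q|^{-1/2}\norm{1_QJ(v_\zeta\psi_{Q,\mathbf c})} .
\]
Fix a finite $(\eps/100)$-net of the unit sphere of $\C^2$.

We now measure how atypical the field is on a cube. For $Q\in\cQ$, let $X_Q$ be
the largest of those of the following quantities that apply to $Q$, the suprema
being over $|\zeta-1|\le\delta_1$:
\begin{align*}
 &\sup_\zeta\ \max_{n=0,\pm2}\ |Q|^{-1/2}\Bigl|\int_Q\e^{\im n\kappa x_1}v_\zeta\Bigr|
   &&\text{for every }Q,\\
 &\sup_\zeta\ \sup_{x\in Q}|v_\zeta(x)| &&\text{for }Q\in\cQ_1,\\
 &(\theta|Q|)^{1/2}\max_{\mathbf c\in\text{net}}
   |N_Q(\mathbf c)-\E N_Q(\mathbf c)| &&\text{for }Q\in\cQ_{r_1}.
\end{align*}
The variable $X_Q$ depends only on $\xi$.

\begin{lem}\label{lem:X}
For every finite $\cA\subset\cQ$,
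\begin{equation}\label{eq:peierls}
 \E\exp\Bigl(\frac2T\sum_{Q\in\cA}X_Q^2\Bigr)\le C^{|\cA|}.
\end{equation}
If $Q\in\cQ_{r_1}$ and $X_Q\le T$, then for $\zeta=\e^{\im\theta}$ and all
$\mathbf c\in\C^2$,
\begin{equation}\label{eq:golden}
 \norm{1_QJ(v_\zeta\psi_{Q,\mathbf c})}\ \ge\
 \Bigl(1-\frac\eps{20}\Bigr)\sqrt\gamma\,\norm{1_Q\psi_{Q,\mathbf c}} .
\end{equation}
\end{lem}

\begin{proof}
We use Gaussian concentration \cite{Bogachev}: if
$|Y(\xi+g)-Y(\xi)|\le\Lambda\norm g$ for all $g\in L^2$, then
$\mathbb P(|Y-\E Y|>s)\le2\e^{-s^2/2\Lambda^2}$.

Cauchy's formula bounds each supremum over $\zeta$ by an $L^2$ average over the
circle $|\zeta-1|=2\delta_1$. Hence on each scale
\[
 \sum_{Q\in\cQ_r}|X_Q(\xi+g)-X_Q(\xi)|^2\le C\norm g^2 .
\]
For the first quantity this is Cauchy--Schwarz. For the second it is the Sobolev
inequality on unit cubes, since $w_\zeta(p)$ maps $L^2$ into $H^{(d+\delta)/2}$.
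For the third it is \eqref{eq:J}. Also $\E X_Q^2\le C$. In the three cases this
follows from the boundedness of $w_\zeta$, the H\"older continuity of the
covariance, and concentration, respectively. Therefore
$Y=(\sum_{\cA}X_Q^2)^{1/2}$ has $(\E Y)^2\le C|\cA|$ and
$\Lambda^2\le C\log(1/\lambda)=o(T)$. This gives \eqref{eq:peierls}.

For the second claim, note that $|J_0|^2=\chi^2\Im(1/L_0)$ converges weakly to
$\pi\chi^2\delta(p^2-E)$, and that $|w_\zeta|^2\to u^2$ uniformly. Now
\begin{multline*}
 \E|J(v_\zeta\psi_{Q,\mathbf c})(x)|^2\\
 =\int|w_\zeta(q)|^2\Bigl|\sum_\pm c_\pm\e^{\pm\im\kappa(x-x_Q)_1}
 J(q\pm\kappa e_1)\Bigr|^2\frac{\di q}{(2\pi)^d}.
\end{multline*}
The cross term is bounded and oscillates in $x_1$, so its mean over $Q$ is
$O(1/r_1)$. Thus $\E N_Q(\mathbf c)^2=\gamma_\chi+o(1)$ for $|\mathbf c|=1$. The
variance of $N_Q(\mathbf c)$ is at most $C/(\theta|Q|)\le CT^{-10}$. So
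$X_Q\le T$ implies $N_Q=\sqrt{\gamma_\chi}+o(1)$ on the net. Since $N_Q$ is a
seminorm, $N_Q\ge(1-\eps/50)\sqrt{\gamma_\chi}$ on the whole sphere. Finally,
$\norm{1_Q\psi_{Q,\mathbf c}}^2=(1+o(1))|Q||\mathbf c|^2$.
\end{proof}

We replace $t_Q$ by $t_Q-\im y_Q(t_Q)$, where
\begin{equation*}
 y_Q(t)=\frac{X_Q}T\,\mathbf 1[X_Q>T]+\frac12(|t|-T)_+ .
\end{equation*}
The potential $\lambda(v_\zeta+U)$ then becomes
\begin{equation*}
 W=\lambda(v_\zeta+U)-\im S,\qquad S=\sum_rS_r,\qquad
 S_r=\lambda\sigma\sum_{Q\in\cQ_r}y_Q(t_Q)h_Q .
\end{equation*}
By \eqref{eq:peierls}, each moment of $S(x)$ is $O(\lambda^\infty)$, uniformly in
$x$. The properties of $h$ give
\begin{equation}\label{eq:temper}
 S_r(x)\le C\jb{(x-x')/r}^{d+1}S_r(x'),\qquad |\nabla S|+|\nabla^2S|\le CS .
\end{equation}
In particular $S=O(\jb x)$ almost surely.

On a cube $Q\in\cQ_r$ we have
\begin{equation}\label{eq:XS}
 \lambda r^{-d/2}X_Q\le\lambda Tr^{-d/2}+CT^7S_r .
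\end{equation}
Moreover $|t_Q|\le T+2y_Q$, and
$\Im v_\zeta=(v_\zeta-v_{\bar\zeta})/2\im$ can be bounded by Cauchy's estimate.
For $|\zeta-1|<2\theta$ we obtain
\begin{equation}\label{eq:pointwise}
\begin{gathered}
 |W-\lambda v_\zeta|\le C\lambda\sigma T+3S,\qquad
 \lambda|v_\zeta|+|W|\le C\lambda T+CT^7S,\\
 \lambda|\Im v_\zeta|\le C\theta\lambda T+CS/T .
\end{gathered}
\end{equation}

\subsection{The resolvent bound}
The spectral parameter is $z=E+\mu$. Call
$(\zeta,\mu,\beta)\in\C\times\C\times\R^d$ {\em $\eps$-admissible} if, for some
$\eta$,
\begin{equation*}
 |\mu-\im\eta|+2\kappa|\beta|<(1-\eps)\lambda^2\gamma
\end{equation*}
and one of the following holds:
\begin{enumerate}
\item[(a)] $\zeta=\e^{\im\theta}$ and $0\le\eta\le\lambda$;
\item[(b)] $|\zeta-1|<2\theta$, $\Im\zeta\ge0$ and $\eta=\lambda$.
\end{enumerate}
Case (b) serves to connect case (a) with real $\zeta$. The next estimate is
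deterministic. It holds for every realization with $S=O(\jb x)$.

\begin{prop}\label{prop:res}
For $\eps$-admissible parameters, $L_0(p+\im\beta)+W-\mu$ is invertible on the
domain $\{\psi\in H^2:S\psi\in L^2\}$. Its inverse $R_\beta$ satisfies
\[
 \norm{R_\beta}\le\frac{2}{\eps\lambda^2\gamma},\qquad
 \norm{R_\beta}_{L^2\to H^2}\le\lambda^{-5/2}.
\]
\end{prop}

\begin{proof}
Let $\psi\in C_c^\infty$, put $f=(L_0+W)\psi$, and write
$\jb S_\psi=\int S|\psi|^2$. By \eqref{eq:pointwise},
\begin{equation}\label{eq:ImW}
 \Im W\le o(\lambda)-S/2 .
\end{equation}
Take the imaginary part of $\langle S\psi,f\rangle$. Using $\Im\zeta^{-2}\le0$ and
\eqref{eq:temper}, we find $\norm{S\psi}\le C(\norm f+\norm\psi_{H^1})$. The
ellipticity of $L_0$, \eqref{eq:pointwise} and interpolation then give
\begin{equation}\label{eq:H2}
 \norm\psi_{H^2}+\norm{S\psi}\le CT^{14}(\norm f+\norm\psi).
\end{equation}
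So the operator is closed on the stated domain, and $C_c^\infty$ is a core.

In Steps 1--3 we take $\zeta=\e^{\im\theta}$ and write $v=v_\zeta$. Define the
dissipation $\cD$ and a majorant $\cN$ by
\[
 \cD=\sin2\theta\,\norm{\nabla_\perp\psi}^2+\jb S_\psi,\qquad
 \cN^2=\cD+\norm f^2+\lambda^2\norm\psi^2 .
\]

{\em Step 1: $\psi$ is nearly axial.} Use fixed smooth Fourier cutoffs with
disjoint compact supports, equal to $1$ near $\pm\kappa e_1$, to write
\[
 \psi=\e^{\im\kappa x_1}\psi_++\e^{-\im\kappa x_1}\psi_-+\psi',\qquad
 \cE=\norm{\nabla\psi_+}^2+\norm{\nabla\psi_-}^2+\norm{\psi'}^2 .
\]
The cutoffs have Schwartz kernels, so \eqref{eq:temper} gives
$\int S|\psi_\pm|^2\le C\jb S_\psi$. We claim that
\begin{equation}\label{eq:step1}
 \cE\le C\theta^{-1}\cN^2 .
\end{equation}

The inequality
\[
 \min\bigl(1,|p-\kappa e_1|,|p+\kappa e_1|\bigr)
 \le C\bigl(|p_\perp|+\jb p^{-2}|L_0(p)|\bigr)
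\]
shows that $\cE\le C\norm{\nabla_\perp\psi}^2+C\norm{L_0\psi}_{H^{-2}}^2$. Let
$\chi_1$ be a smooth function of $T^7S$, equal to $0$ where $T^7S\le1$ and to
$1$ where $T^7S\ge2$. Its first two derivatives are bounded, by
\eqref{eq:temper}. By duality,
\[
 \norm{\chi_1L_0\psi}_{H^{-2}}^2\le C\int_{T^7S\ge1}|\psi|^2\le CT^7\jb S_\psi .
\]
For the rest we use $L_0\psi=f-W\psi$ and \eqref{eq:pointwise}:
\[
 \norm{(1-\chi_1)L_0\psi}^2\le
 C\bigl(\norm f^2+\lambda^2T^2\norm\psi^2+T^7\jb S_\psi\bigr).
\]
This proves \eqref{eq:step1}.

{\em Step 2: the imaginary part of $v$ is negligible.} Let
$\omega=\lambda\e^{\im n\kappa x_1}\Im v$ with $n\in\{0,\pm2\}$. In this step a
superscript $(r)$ denotes the average over the cubes of $\cQ_r$. Cauchy's
estimate and \eqref{eq:XS} give
\[
 |\omega^{(r)}|\le C\theta\lambda Tr^{-d/2}+CS_r/T ,
\]
and $|\omega|$ itself obeys this bound with $r=1$. For a Schwartz function $F$,
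\[
 \int\omega F=\int\omega(F-F^{(1)})
 +\sum_{r<r_2}\int\omega^{(r)}(F^{(r)}-F^{(2r)})+\int\omega^{(r_2)}F^{(r_2)} .
\]
Poincar\'e's inequality gives $\norm{F-F^{(r)}}_1\le Cr\norm{\nabla F}_1$. By
\eqref{eq:temper}, $S_r$ varies by a bounded factor on cubes of side $2r$. Since
$d\ge2$, we have $r^{1-d/2}\le1$ and $r_2^{-d/2}\le\lambda$. Therefore
\[
 \Bigl|\int\omega F\Bigr|\le
 C\theta\lambda T\bigl(\log(1/\lambda)\norm{\nabla F}_1+\lambda\norm F_1\bigr)
 +\frac CT\int S|F| .
\]

Apply this to the four products $\psi_\pm\overline{\psi_\pm}$ and
$\psi_\pm\overline{\psi_\mp}$ that make up $|\psi-\psi'|^2$. The difference
$|\psi|^2-|\psi-\psi'|^2$ has $L^1$ norm at most $C\cE^{1/2}\norm\psi$, and for it
we use \eqref{eq:pointwise} directly. The result is
\[
 \lambda\Bigl|\int\Im v\,|\psi|^2\Bigr|\le
 C\theta\lambda T\bigl(\log(1/\lambda)\cE^{1/2}+\lambda\norm\psi\bigr)\norm\psi
 +\frac CT\cD .
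\]
By \eqref{eq:step1} and $\theta^{1/2}T=T^{-3}$, the right side is $o(\cN^2)$.
Thus
\begin{equation}\label{eq:step2}
 -\Im\langle\psi,f\rangle=\cD+o(\cN^2).
\end{equation}

{\em Step 3: the golden rule.} Call $Q\in\cQ_{r_1}$ {\em damped} if
$S\ge\lambda^{3/2}$ throughout $Q$. The part of $\psi$ on damped cubes has norm at
most $\lambda^{-3/4}\cD^{1/2}$.

Let $Q$ be undamped. Then $X_Q\le T$, since otherwise
$S\ge c\lambda\sigma r_1^{-d/2}\ge\lambda^{3/2}$ on $Q$. By \eqref{eq:temper},
$S\le Cr_1^{d+1}\lambda^{3/2}$ on the tripled cube $3Q$. Hence
\eqref{eq:pointwise} gives $|v|\le CT$ and $|W-\lambda v|\le C\lambda\sigma T$ on
$3Q$.

Let $\psi_Q$ be the axial wave obtained by dropping $\psi'$ and replacing
$\psi_\pm$ by their means over $3Q$. Poincar\'e's inequality gives
$\sum_Q\norm{1_{3Q}(\psi-\psi_Q)}^2\le Cr_1^2\cE$. Apply $1_QJ$ to the identity
\[
 \lambda v\psi_Q=-L_0\psi+f-(W-\lambda v)\psi-\lambda v(\psi-\psi_Q).
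\]
Only values on $3Q$ enter. Take the $\ell^2$ norm over undamped $Q$, using
\eqref{eq:golden} on the left and \eqref{eq:J} on the right. We get
\begin{multline*}
 \Bigl(1-\frac\eps{20}\Bigr)\lambda\sqrt\gamma
 \Bigl(\sum_{Q\text{ undamped}}\norm{1_Q\psi_Q}^2\Bigr)^{1/2}\\
 \le\cD^{1/2}+\lambda^2\norm\psi+
 C\theta^{-1/2}\bigl(\norm f+\lambda\sigma T\norm\psi+\lambda Tr_1\cE^{1/2}\bigr).
\end{multline*}
The square root on the left is at least
$\norm\psi-\lambda^{-3/4}\cD^{1/2}-Cr_1\cE^{1/2}$. Using
$\theta^{-1/2}\sigma T=1/T$ and \eqref{eq:step1}, we conclude that
\begin{equation}\label{eq:step3}
 \Bigl(1-\frac\eps{20}\Bigr)\lambda\sqrt\gamma\,\norm\psi
 \le\cD^{1/2}+C\theta^{-1/2}\norm f+o(\cN).
\end{equation}

{\em Step 4: conclusion.} Suppose, for a contradiction, that $\norm\psi=1$ and
\[
 \norm{(L_0(p+\im\beta)+W-\mu)\psi}\le\tfrac\eps2\lambda^2\gamma .
\]
Put $P=\norm{\nabla\psi}$. Then
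\begin{equation}\label{eq:f}
 \norm{f-\im\eta\psi}\le\tfrac\eps2\lambda^2\gamma+|\mu-\im\eta|
 +(2+o(1))|\beta|P+C\lambda^4 .
\end{equation}
The real part of $\langle\psi,f\rangle$ gives
\begin{equation}\label{eq:P}
 (1-o(1))P^2\le E+o(1)+C\lambda^2P+CT^7\jb S_\psi .
\end{equation}

In case (b), the imaginary part and \eqref{eq:ImW} give
$\lambda+\frac12\jb S_\psi\le o(\lambda)+C\lambda^2P$. By \eqref{eq:P} this forces
$P\le C$, and then it is impossible.

In case (a), \eqref{eq:step2} gives
$\eta+\cD\le\norm{f-\im\eta\psi}+o(\cN^2)$. In particular
$\cD\le C\lambda^2(1+P^2)$, so $P\le\kappa+o(1)$ by \eqref{eq:P}. Inserting this
in \eqref{eq:f} and using admissibility,
\[
 \eta+\cD\le\bigl(1-\tfrac\eps2+o(1)\bigr)\lambda^2\gamma .
\]
Hence $\norm f\le C\lambda^2$ and $\cN\le C\lambda$. Now \eqref{eq:step3} reads
$1-\eps/20\le\sqrt{1-\eps/2}+o(1)$, which is false.

So the operator is bounded below by $\frac\eps2\lambda^2\gamma$. The same is true
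of its transpose, which has $-\beta$ in place of $\beta$. If the range were not
all of $L^2$, some nonzero $\psi\in L^2\cap H^2_{\rm loc}$ would solve the
transposed homogeneous equation. Since $W=O(\jb x)$, Caccioppoli's inequality
gives $\int_{|x|\le n}|\nabla\psi|^2=O(n)$. Smooth cutoffs of $\psi$ at scale
$n\to\infty$ would then violate the lower bound. Finally, the $H^2$ bound follows
from \eqref{eq:H2}.
\end{proof}

Write $R=R_0=(L_0+W-\mu)^{-1}$. The domain does not depend on the parameters, so
$R$ is holomorphic in $\mu$ and $\zeta$. The Combes--Thomas argument gives
$R_\beta=\e^{\beta\cdot x}R\e^{-\beta\cdot x}$. If $(\zeta,\mu,\beta)$ is
$2\eps$-admissible, we may apply the proposition to every vector of length
$|\beta|+2c\lambda^2$. This gives
\begin{equation}\label{eq:CT}
 \norm{1_jR1_{j'}}+\norm{1_j(1-\Delta)R1_{j'}}
 \le\lambda^{-3}\e^{-(|\beta|+2c\lambda^2)|j-j'|}.
\end{equation}
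Since $R$ equals its transpose, the same bound holds for $R(1-\Delta)$.

We shall apply $R$ to plane waves $\e_k(x)=\e^{\im k\cdot x}$ with $\Im k=\beta$.
A {\em $k$-field} is a random function $F$ such that $\e_{-k}F$ is stationary
under $r_2\Z^d$, jointly with $W$. For a $k$-field $F$, a $(-k)$-field $F'$ and
any $Q\in\cQ_{r_2}$, let
\[
 \norm F_*^2=\frac1{|Q|}\E\int_Q|\e_{-k}F|^2,\qquad
 (F',F)=\frac1{|Q|}\E\int_QF'F .
\]
When these norms are finite, $RF$ is defined by \eqref{eq:CT}, and
\begin{equation}\label{eq:transfer}
 \norm{RF}_*\le C\lambda^{-2}\norm F_*,\qquad (F',RF)=(RF',F).
\end{equation}
To see this, restrict the fields to a large box, use the bound on $R_\beta$ or
the symmetry of $R$, and divide by the volume. The boundary terms vanish in the
limit by \eqref{eq:CT}.

\subsection{The cost of the absorbers}
Moving the variable $t_Q$ to the contour $t-\im y_Q(t)$ multiplies the Gaussian
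measure by
\[
 Z_Q=\bigl(1-\im y_Q'(t_Q)\bigr)\exp\bigl(\im t_Qy_Q(t_Q)+y_Q(t_Q)^2/2\bigr).
\]

\begin{prop}\label{prop:avg}
Let $(\zeta,\mu,\Im k)$ be $2\eps$-admissible. As the finite set $\cM$ increases
to $\cQ$, the operators $\E\bigl[R\prod_{Q\in\cM}Z_Q\bigr]$ converge strongly to a
translation invariant operator $\cG_\zeta$. Its symbol is holomorphic in
$(\mu,k)$ and satisfies
\begin{equation}\label{eq:avg}
 \hG_\zeta(k)=(\e_{-k},R\e_k)+O(\lambda^\infty)\jb k^{-4}.
\end{equation}
In case (b) the symbol is holomorphic in $\zeta$ for $\Im\zeta>0$ and continuous
up to real $\zeta$. For real $\zeta$ and $k$,
\begin{equation}\label{eq:physical}
 \hG_\zeta(k)=\hG\bigl((k_1,k_\perp/\zeta);E+\mu\bigr).
\end{equation}
\end{prop}

\begin{proof}
Given $\xi$, the $Z_Q$ are independent. They have mean $1$ by Cauchy's theorem,
because the contour has slope at most $1/2$. If $X_Q\le T$, then $Z_Q=1$ unless
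$|t_Q|>T$. In all cases $|Z_Q|\le2\exp(X_Q^2/T^2+t_Q^2/4)$. It follows that
$\E\bigl[|t_Q||Z_Q-1|\bigm|\xi\bigr]\le C\e^{-T}\e^{2X_Q^2/T}$. By
\eqref{eq:peierls},
\begin{equation}\label{eq:Z}
 \E\prod_{Q\in\cA}|t_Q||Z_Q-1|\le(C\e^{-T})^{|\cA|}.
\end{equation}

Expand $\prod_{\cM}Z_Q=\sum_{\cA\subset\cM}\prod_{\cA}(Z_Q-1)$, and fix $\cA$
with $|\cA|=n\ge1$. For $\cA'\subset\cA$, let $R^{\cA'}$ be $R$ with $t_Q$ set to
zero for all $Q\in\cA\setminus\cA'$. These operators also satisfy \eqref{eq:CT}.
Restoring $t_Q$ adds a potential $D_Q$ with $|D_Q|\le|t_Q|h_Q$. Since $Z_Q-1$ has
conditional mean zero, in $\E[R\prod_\cA(Z_Q-1)]$ we may replace $R$ by
\begin{multline}\label{eq:firstvisit}
 \sum_{\cA'\subset\cA}(-1)^{|\cA\setminus\cA'|}R^{\cA'}\\
 =(-1)^n\sum R^{\emptyset}D_{Q_1}R^{\{Q_1\}}D_{Q_2}\cdots
 D_{Q_n}R^{\{Q_1,\dots,Q_n\}},
\end{multline}
where the last sum is over the orderings of $\cA$. To check
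\eqref{eq:firstvisit}, start from $\cA''=\emptyset$ and iterate
\[
 R^{\cA'}=R^{\cA''}-\sum_{Q\in\cA'\setminus\cA''}R^{\cA''}D_QR^{\cA'},
\]
adding $Q$ to $\cA''$ at each step. This writes $R^{\cA'}$ as a sum over
sequences of distinct elements of $\cA'$. M\"obius inversion keeps the sequences
that exhaust $\cA$.

Insert $\sum_j1_j$ at each $D_{Q_i}$, and extract $(1-\Delta)^{-1}$ from the two
outer resolvents. Use \eqref{eq:CT}, \eqref{eq:Z}, and the bounds
$\sum_Q\norm{1_jh_Q}_\infty\le C$ and
$\sum_j\e^{-c\lambda^2|j|}\le C\lambda^{-2d}$. The $(j,j')$ blocks of all terms
with $|\cA|=n$ then have total norm at most
\[
 \lambda^{-3}\bigl(C\lambda^{-3-2d}\e^{-T}\bigr)^n
 \e^{-(|\Im k|+c\lambda^2)|j-j'|}.
\]
So the limit exists, and $\cG_\zeta=\E R+(1-\Delta)^{-1}B(1-\Delta)^{-1}$ with
\begin{equation}\label{eq:B}
 \norm{1_jB1_{j'}}\le O(\lambda^\infty)\,\e^{-(|\Im k|+c\lambda^2)|j-j'|}.
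\end{equation}
The weights $Z_Q$ do not depend on $\zeta$ or $\mu$, and the blocks converge
uniformly. Hence $\cG_\zeta$ inherits holomorphy and continuity from $R$.

Now let $\zeta$ be real, in case (b). Then $v_\zeta$ is real and $h_Q\ge0$. So
the resolvent is holomorphic, and bounded by $1/\Im\mu$, as the coefficients of
$h_Q$ with $Q\in\cM$ range over the lower half plane. Given $\xi$, we may
therefore return these contours to the real axis. Thus $\E[R\prod_\cM Z_Q]$ is
the unweighted expectation of the resolvent in which only cubes outside $\cM$
contribute to $S$. As $\cM\uparrow\cQ$ this remaining absorber tends to zero
locally uniformly. Since $C_c^\infty$ is a core for the limiting self-adjoint
operator, the resolvents converge strongly. We conclude that
$\cG_\zeta=\E(L_0+\lambda V_\zeta-\mu)^{-1}$, which is \eqref{eq:physical}.

In particular $\cG_\zeta$ commutes with translations for real $\zeta$. By Schwarz
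reflection it does so throughout case (b), and by continuation in $\mu$ it does
so in case (a). The symbol is $(\e_{-k},\cG_\zeta\e_k)$. Its holomorphy and
\eqref{eq:avg} follow from \eqref{eq:CT} and \eqref{eq:B}.
\end{proof}

\section{Proofs}

We first evaluate $\hG_\zeta$, and then return to the unscaled problem to prove
the two theorems. Since $\eps$ is arbitrary, it suffices to prove them with
$3\eps$ in place of $\eps$. Put
\[
 b_*(k)=L_0(k)-\mu-\lambda^2\Gamma_*,\qquad
 m(p)=|p_1^2-E|+p_\perp^2+\lambda^2 ,
\]
where $\Gamma_*=\Gamma_*(E,e_1)$. Integrating first in $p_1$, we find that over
any fixed ball
\begin{equation}\label{eq:m}
\begin{gathered}
 \int m^{-1}\le C,\qquad \int m^{-3/2}\le C\log\frac1\lambda,\\
 \int m^{-2}\le\begin{cases}C/\lambda,&d=2,\\ C\log(1/\lambda),&d\ge3.\end{cases}
\end{gathered}
\end{equation}
For $d\le3$ the last bound holds for the integral over $\R^d$.

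With the resolvent bound in hand, a few steps of perturbation theory suffice.
Suppose that $\phi_\pm$ are $(\pm k)$-fields with $\E\phi_\pm=\e_{\pm k}$, that
they and their first two derivatives have finite norm, and that
\[
 (L_0+W-\mu)\phi_\pm=b\,\e_{\pm k}+\rho_\pm,\qquad |b|\le C\jb k^2 .
\]
A cutoff argument using \eqref{eq:CT} gives $\phi_\pm=bR\e_{\pm k}+R\rho_\pm$.
Pair the equation for $\phi_+$ with $b\,\e_{-k}$ and use \eqref{eq:transfer}:
\[
 b=b^2(\e_{-k},R\e_k)+(\phi_--R\rho_-,\rho_+).
\]
By \eqref{eq:avg}, it follows that
\begin{equation}\label{eq:twosided}
 |b^2\hG_\zeta(k)-b|\le
 \bigl(\norm{\phi_-}_*+C\lambda^{-2}\norm{\rho_-}_*\bigr)\norm{\rho_+}_*
 +O(\lambda^\infty).
\end{equation}
Take first $\phi_\pm=\e_{\pm k}$ and $b=L_0(k)-\mu$. Since also
$|\hG_\zeta|\le C\lambda^{-2}$, we get the rough bound
\begin{equation}\label{eq:rough}
 |\hG_\zeta(k)-1/b_*(k)|\le C_\lambda\jb k^{-4},\qquad k\in\R^d,
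\end{equation}
uniformly over $2\eps$-admissible parameters. A better choice gives the following.

\begin{lem}\label{lem:born}
Let $\zeta=\e^{\im\theta}$ and $k=p+\im\beta$, with
$|\mu|+2\kappa|\beta|<(1-2\eps)\lambda^2\gamma$. Put $\tau=T\lambda^2$ and
\[
 \Gamma^\sharp(k)=\int\frac{u_\zeta(q-k)^2}{L_0(q)-\im\tau}\frac{\di q}{(2\pi)^d},
 \qquad b(k)=L_0(k)-\mu-\lambda^2\Gamma^\sharp(k).
\]
Then $|\Gamma^\sharp|+|\nabla\Gamma^\sharp|\le C/\theta$, and for real $t$
\begin{equation}\label{eq:axis}
 \Gamma^\sharp(te_1)=\Gamma_0(E+\im0;te_1)+O(\tau).
\end{equation}
Moreover
\begin{equation}\label{eq:born}
 \min(|b|,|b_*|)\ge c\bigl(\lambda^2+\theta m(p)\bigr),\qquad
 \Bigl|\hG_\zeta(k)-\frac1b\Bigr|\le\frac{\lambda^{12/5}}{|b|^2}.
\end{equation}
\end{lem}

\begin{proof}
Let $K=(L_0-\im\tau)^{-1}$. For real $q$, the modulus of $L_0(q)-\im\tau$ is at
least $c\theta m(q)$ and at least $c\tau\jb q$. Replacing $q$ by $q+\im\beta$
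changes it by $O(\lambda^2\jb q)$. Therefore
\begin{equation}\label{eq:K}
 |K(q+\im\beta)|\le C/(\theta m(q)).
\end{equation}
The bounds on $\Gamma^\sharp$ follow from \eqref{eq:m}, \eqref{eq:K} and Cauchy's
estimate for $\nabla u_\zeta^2$.

For $k=te_1$, the integral defining $\Gamma^\sharp$ is holomorphic in $\zeta$
and, by a change of variables, constant for real $\zeta$. So it equals
$\Gamma_0(E+\im\tau;te_1)$. As a function of $z$, $\Gamma_0$ is the Stieltjes
transform of an integrable density that is smooth near $I$, with bounds uniform
in $t$. This proves \eqref{eq:axis}. Since $\Gamma_0$ is even in $k$, we also get
\begin{equation}\label{eq:lip}
 |\Gamma^\sharp(k)-\Gamma_*|\le C\theta^{-1}\min\bigl(1,m(p)^{1/2}\bigr).
\end{equation}

Next we bound $b$ and $b_*$ from below. If $m(p)\ge\lambda$, then
$|L_0(p)|\ge c\theta m(p)$, and this dominates all other terms. If
$m(p)\le\lambda$, then $|p|=\kappa+o(1)$. By \eqref{eq:lip}, both $b$ and $b_*$
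then differ from $L_0(p)-\lambda^2\Gamma_*$ by at most $(1-\eps)\lambda^2\gamma$.
The latter number has imaginary part at most $-\lambda^2\gamma$. Hence both have
modulus at least
$\eps|L_0(p)-\lambda^2\Gamma_*|\ge c(\lambda^2+|L_0(p)|)$. This gives the first
part of \eqref{eq:born}.

For the second part we work with fields $F$ such that $\e_{-k}F$ is a stationary
element of the $n$th Wiener chaos of $(\xi,U)$, with $n\le4$. Such a field is
given by a symmetric kernel in momenta $q_1,\dots,q_n$. A Fourier multiplier $g$
acts on the kernel as multiplication by $g(k+q_1+\dots+q_n)$. Multiplication by
$v_\zeta+U$ is a sum $V^++V^-$, where $V^\pm$ changes $n$ by $\pm1$.
Symmetrization does not increase the $L^2$ norm of a kernel, so
\[
 \norm{gV^+F}_*^2\le C\norm F_*^2\ \sup_{p'\in\R^d}
 \int|g(k+p'+q)|^2\jb q^{-d-\delta}\di q .
\]
By duality the same bound holds for $V^-g$. Taking $g=1$, $K$ and $|K|^{1/2}$,
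and using \eqref{eq:m} and \eqref{eq:K}, we find
\begin{equation*}
 \norm{V^+}\le C,\qquad \norm{\lambda KV^+}\le C\lambda^{1/2}/\theta,\qquad
 \norm{V^-KV^+}\le C/\theta .
\end{equation*}
Since $w_\zeta^2+a=u_\zeta^2$, a shift of the integration variable gives
$V^-KV^+\e_k=\Gamma^\sharp(k)\e_k$.

Let $\phi_n=(-\lambda KV^+)^n\e_k$ and $\phi_+=\phi_0+\phi_1+\phi_2+\phi_3$. Then
$(L_0+W-\mu)\phi_+=b\,\e_k+\rho_+$, where
\begin{multline*}
 \rho_+=(\im\tau-\mu)(\phi_1+\phi_2+\phi_3)+\lambda V^+\phi_3\\
 -\lambda^2V^-KV^+(\phi_1+\phi_2)-\im S\phi_+ .
\end{multline*}
The last term has norm $O(\lambda^\infty)$, by H\"older's inequality and the
equivalence of moments on a chaos. Hence $\norm{\phi_+}_*\le2$ and
$\norm{\rho_+}_*\le C\lambda^{5/2}\theta^{-3}$. Define $\phi_-$ in the same way
with $-k$; it has the same $b$, since $b$ is even. As
$\theta^{-1}\le\lambda^{-1/250}$, \eqref{eq:twosided} completes the proof.
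\end{proof}

\subsection{Proof of Theorem \ref{thm}}
Let $d\le3$, $x=re_1$ and $z=E+\mu$. We claim that for $2\eps$-admissible
$(\zeta,\mu,0)$ with $\Im\mu>0$,
\begin{multline}\label{eq:kernel}
 \cG(x;z)-G_0(x;z+\lambda^2\Gamma_*)\\
 =\zeta^{1-d}\int\e^{\im k_1r}\Bigl(\hG_\zeta(k)-\frac1{b_*(k)}\Bigr)
 \frac{\di k}{(2\pi)^d}.
\end{multline}
For real $\zeta$ this is \eqref{eq:physical} and a change of variables. By
\eqref{eq:rough} the right side is holomorphic in $\zeta$ in case (b), so it is
constant in $\zeta$. We may therefore set $\zeta=\e^{\im\theta}$, and then
continue in $\mu$ through case (a). This proves the claim. The right side is
holomorphic at $\mu=0$, so the boundary value exists and is given by
\eqref{eq:kernel} with $\mu=0$.

Put $\alpha=(1-\frac52\eps)/2\ell$, so that
$2\kappa\alpha=(1-\frac52\eps)\lambda^2\gamma$. Lemma \ref{lem:born} allows us to
shift $k_1$ to $k_1+\im\alpha$, which produces the factor $\e^{-\alpha r}$. Split
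the integrand into $\hG_\zeta-1/b$ and
\[
 F=\frac1b-\frac1{b_*}=\frac{\lambda^2(\Gamma^\sharp-\Gamma_*)}{b\,b_*}.
\]
By \eqref{eq:born} and \eqref{eq:m}, in both dimensions,
\[
 \int\Bigl|\hG_\zeta-\frac1b\Bigr|\le C\lambda^{12/5}\theta^{-2}\int m^{-2}
 \le\lambda^{d-1+3/8}.
\]
By \eqref{eq:lip}, \eqref{eq:born} and $m\ge\lambda^2$,
\[
 |F|\le C\lambda^2\theta^{-3}\min(m^{-3/2},m^{-2}),\qquad
 |\partial_{k_1}F|\le C\lambda\theta^{-4}m^{-2}.
\]
Thus $\int|F|\le\lambda^{3/2}$, which for $d=2$ is smaller than the previous
bound. For $d=3$ we also have $\int|\partial_{k_1}F|\le\lambda^{1/2}$, and an
integration by parts bounds the contribution of $F$ by $C\lambda^{1/2}/\jb r$.

Altogether, the modulus of \eqref{eq:kernel} at $\mu=0$ is at most
\[
 C\lambda^{3/8}\bigl(\lambda^{d-1}+\jb r^{-1}\bigr)\e^{-\alpha r}.
\]
Since $\lambda^{d-1}\e^{-\eps r/4\ell}\le C\jb r^{-(d-1)/2}$, this is
\eqref{eq:main} with $3\eps$ in place of $\eps$. \qed

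\medskip
Part (i) of Corollary \ref{cor} is immediate, and part (ii) follows on choosing
$\eps<1/(2M)$. For (iii), recall that
\[
 \int\Im\frac{\di N_\lambda(E')}{E'-z}=\int\Im\hG(k;z)\frac{\di k}{(2\pi)^d}.
\]
The proof above applies at $r=0$, where the left side of \eqref{eq:kernel} is
defined by continuity. It shows that this Poisson integral extends continuously
to a neighborhood of $E$ on the real axis. Its value at $E$ differs by at most
$\lambda^{1/3}$ from the free Poisson integral at $E+\lambda^2\Gamma_*$, which is
$\pi N_0'(E)+O(\lambda^2)$.

\subsection{Proof of Theorem \ref{thm:self}}
For real $t$ and real $\zeta$, \eqref{eq:physical} reads
$\hG_\zeta(te_1)=\hG(te_1;E+\mu)$. Continuing first in $\zeta$ and then in $\mu$,
as above, we see that $\hG_\zeta(te_1)$ with $\zeta=\e^{\im\theta}$ continues
$\hG(te_1;E+\mu)$ holomorphically to the region
\[
 |\mu|+2\kappa|\Im t|<(1-2\eps)\lambda^2\gamma .
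\]
By \eqref{eq:born}, $|b\hG_\zeta-1|\le\lambda^{12/5}/|b|\le C\lambda^{2/5}$ there.
So $\hG_\zeta$ does not vanish, and $1/\hG_\zeta=b+O(\lambda^{12/5})$. It follows
that
\[
 \Gamma_\lambda(z;te_1)=\lambda^{-2}\bigl(t^2-z-1/\hG_\zeta(te_1)\bigr)
 =\Gamma^\sharp(te_1)+O(\lambda^{2/5})
\]
is holomorphic in the region. The estimate \eqref{eq:self} follows from
\eqref{eq:axis} and the bound on $\nabla\Gamma^\sharp$.

For the last assertion, apply $\e^\Delta$ to both kernels on the left of
\eqref{eq:kernel}. This inserts the factor
$\exp(-k_1^2-\zeta^{-2}k_\perp^2)$ on the right, so the identity and its proof
hold in every dimension. After the shift $k_1\to k_1+\im\alpha$, the bounds
\eqref{eq:m}, \eqref{eq:born} and \eqref{eq:lip} show that the right side is at
most $\lambda\e^{-\alpha r}$ at $\mu=0$. Finally, the function
$\e^{\alpha|x|}G_0(x;E+\lambda^2\Gamma_*)$ has uniformly bounded integrals over
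unit cubes. Hence the smoothed free kernel is at most $C\e^{-\alpha r}$, and the
proof is complete. \qed

\end{document}
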